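\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\Cone}{Cone}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\HH{{\mathbb H}}
\def\eps{\varepsilon}

\begin{document}

\title[Cohomology of the Higson compactification]{On cohomology of the Higson
compactification of CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the \v Cech cohomology of the Higson compactification of every proper
CAT(0) space of bounded geometry, for both the bounded and the $C_0$ coarse
structure. In dimension $k>0$ the group is trivial if $k$ exceeds the rank of
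the space, and is a rational vector space of dimension continuum otherwise.

No group action is assumed, and bounded geometry cannot be omitted.
\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

A map defined on a proper metric space $X$ is {\em slowly oscillating} if, for
every $R$, the diameter of the image of the ball $B(x,R)$ tends to zero as
$x\to\infty$. The bounded continuous slowly oscillating functions define the
Higson compactification $\overline X$. Its cohomology drew attention because
acyclicity of $\overline X$ would imply Novikov type conjectures~\cite{Ro}.

Acyclicity fails in dimension one~\cite{K}, and
$\check H^k(\overline{\R^n};\Q)\ne0$ for $1\le k\le n$~\cite{DF}. It holds with
finite coefficients for uniformly contractible geodesic spaces of finite
asymptotic dimension~\cite{DFW}. Dranishnikov and Gentimis~\cite{DG} proved that
$\check H^k(\overline{\HH^n})=0$ for even $k>0$, and asked about odd $k>1$. They
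also proved that $\check H^k(h_0\HH^n)=0$ for all $k>1$. Here $h_0X$ is the
Higson compactification for the $C_0$ coarse structure. It is defined by the
bounded uniformly continuous functions.

In this paper we find the exact range of vanishing in nonpositive curvature. A
space $X$ has {\em bounded geometry} if it lies within a bounded distance of a
subset $\Lambda$ with $\sup_x|\Lambda\cap B(x,R)|<\infty$ for all $R$. We call a
map $e:\R^j\to X$, not necessarily continuous, an {\em $m$-chart} if
$$
\bigl|d(e(v),e(w))-|v-w|\bigr|\le 1/m\qquad\text{for }|v|,|w|\le m.
$$
The {\em rank} of $X$ is the largest $j$ for which $m$-charts exist for all $m$.
We prove (Theorems~\ref{main1} and~\ref{main2}) that {\em for every proper CAT(0)
space $X$ of bounded geometry and rank $r$ there are isomorphisms of abstract
groups}
$$
\check H^k(\overline X;\Z)\cong\check H^k(h_0X;\Z)\cong
\begin{cases}\R,&1\le k\le r,\\ 0,&k>r.\end{cases}
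$$
Since $\HH^n$ has rank one, this answers the question of~\cite{DG}. The result
applies to all Hadamard manifolds with curvature bounded below. It also applies
to all proper cocompact CAT(0) spaces, where $r$ is the maximal dimension of a
flat.

The proof rests on a decomposition of $X$ into boundedly many pieces, each of
which can be pushed locally onto approximate flats (Theorem~\ref{dec}). It has
two consequences. First, $X$ has finite asymptotic dimension
(Theorem~\ref{asdim}). Earlier results include finite dimensional cube
complexes~\cite{W} and CAT(0) $3$-manifolds~\cite{PS}; the case of CAT(0) groups
is listed as a problem in~\cite{BCGO}. Second, the $\ell_\infty$-cohomology of
$X$ vanishes above the rank (Theorem~\ref{linf}). This is a form of the linear
isoperimetric inequality. Such inequalities are known for hyperbolic
groups~\cite{Mi}, symmetric spaces and Euclidean buildings~\cite{Le}, Hadamard
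spaces of finite asymptotic Nagata dimension~\cite{P}, and proper cocompact
Hadamard spaces~\cite{Li}, where Property~A is also among the tools. We do not
use these results.

Several ideas are borrowed. The averaging of Busemann functions comes from Adams
and Ballmann~\cite{AB}; see~\cite{AH}, and \cite{NV} for trees, for related uses
of amenable equivalence relations. Section~4 adapts the general position method
behind long thin covers~\cite{BLR},~\cite{KR}. Nerves of covers of growing scale
are used as in~\cite{DFW}, and real cochains are rounded as in Gersten's
argument~\cite[Proposition~2.1]{DG}.

Without bounded geometry the odd dimensional groups can survive even in rank
one. The reason is the loop space obstruction of~\cite[Proposition~1.1]{DG};
compare~\cite{CS}.

\begin{prop}
For every odd $k\ge3$ there is a proper CAT$(-1)$ space $X$ with
$\check H^k(\overline X)\ne0$ and $\check H^k(h_0X)\ne0$.
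\end{prop}
\begin{proof}
All powers of a generator $y\in H^{k-1}(\Omega S^k)$ are rationally nonzero.
Choose finite polyhedra $J_i$ with maps $J_i\to\Omega S^k$ such that $y^i\ne0$
on $J_i$. Evaluation of loops maps the cone $CJ_i$ to $S^k$, and takes $J_i$ and
the vertex to the base point $*$. Embed $CJ_i$ radially in a Euclidean unit ball
of some dimension $n_i$. The cone is a retract of the ball, so the map extends
to a map $g_i$ of the ball.

Let $X$ be a ray to which, at each integer $i\ge1$, the ball of radius $\rho_i$
in $\HH^{n_i}$ is attached by its center. Define $f:X\to S^k$ to be $*$ on the
ray and $g_i\circ(\rho_i^{-1}\exp^{-1})$ on the $i$th ball. The map $\exp^{-1}$
is $1$-Lipschitz. So if $\rho_i$ grows fast enough, $f$ is slowly oscillating
and has an extension $\bar f$ over either compactification.

Suppose that $\bar f^*[S^k]=0$. Then $\bar f$ lifts to the
$K(\Z,k-1)$-fibration over $S^k$ in which the fundamental class $\iota$ of the
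fiber transgresses to $[S^k]$. The lift takes the compact set $\bar f^{-1}(*)$
to the fiber, so some power $\iota^N$ pulls back to zero on it. This set
contains every $J_i$. Since the coboundary $H^{k-1}(J_i)\to H^k(CJ_i,J_i)$ is an
isomorphism, $\iota$ pulls back to $\pm y$ on $J_i$. For $i=N$ this is a
contradiction.
\end{proof}

\section{CAT(0) spaces of bounded geometry}

From now on $X$ is a proper CAT(0) space of bounded geometry and rank $r$. We
assume that $X$ is unbounded, so $r\ge1$; otherwise $X$ is compact and
contractible. We rescale so that every point is within distance $1$ of
$\Lambda$, and fix $o\in\Lambda$. The rank is finite, since a chart gives a
cover of the $10$-ball of $\R^j$ by boundedly many sets of diameter $\le3$.
Constants in $O(\cdot)$ depend only on $X$ and on the cohomological dimension
under consideration.

We use the basic CAT(0) geometry of~\cite{BH}. In particular, in a complete
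CAT(0) space the flats parallel to a given $j$-flat fill a closed convex set
$\R^j\times Y$, its {\em parallel set}. We also use the quadruple inequality
\begin{equation}\label{quad}
d(p,q')^2+d(p',q)^2\le d(p,q)^2+d(p',q')^2+2d(p,p')d(q,q')
\end{equation}
and the barycenter $\bary\mu$ of a finitely supported probability measure. It
lies in the closed convex hull of the support, and is a $1$-Lipschitz function
of $\mu$ for the Wasserstein metric $W_1$; see~\cite{St}.

For $u\in\Lambda$ put $\psi_u(x)=\max\{0,2-d(x,u)\}$ and
$\pi_u=\psi_u/\sum_v\psi_v$. Then $\pi:X\to\ell_1(\Lambda)$ is a Lipschitz map
to a finite dimensional simplicial complex. A tuple $\sigma=(x_0,\dots,x_k)$
defines a singular simplex
$$
[\sigma]:\Delta^k\to X,\qquad[\sigma](t)=\bary\Bigl(\sum t_i\pi(x_i)\Bigr).
$$
This assignment commutes with taking faces. If $\sigma$ has diameter $\le R$,
then $[\sigma]$ is $O(R+1)$-Lipschitz and lies in $B(x_0,R+2)$.

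\begin{prop}[Property A]\label{A}
For all $W\ge1$ and $\eps>0$ there are $D$ and probability measures $\mu_x$ on
$\Lambda\cap B(x,D)$, $x\in X$, such that $\|\mu_x-\mu_y\|_1\le\eps$ whenever
$d(x,y)\le W$.
\end{prop}
\begin{proof}
Let $\theta(x)$ be the vector $(\psi_u(x))$ normalized in $\ell_2(\Lambda)$. The
map $\theta$ is Lipschitz. For $x\in X$ consider the following Markov chain on
$\Lambda$ starting at $o$. In the state $z$, let $z_x\in[z,x]$ be the point at
distance $\min\{3,d(z,x)\}$ from $z$, and pass to $u$ with probability
$\theta_u(z_x)^2$. Every step decreases the distance to $x$ by an amount between
$1$ and $5$ until the chain enters $B(x,3)$, where it stays.

Let $d(x,y)\le W$ and let $L\gg W$ be an integer. If $d(z,x)\ge L$, then
$d(z_x,z_y)\le6W/d(z,x)$ by comparison. Hence
$$
\langle\theta(z_x),\theta(z_y)\rangle\ge1-O\bigl(W^2/d(z,x)^2\bigr).
$$
Stop the chains of $x$ and $y$ when they enter $B(x,L)$. Let $P_x,P_y$ be the
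laws of the stopped paths started at $z$, and put
$\alpha(z)=\langle\sqrt{P_x},\sqrt{P_y}\rangle$. Then $\alpha=1$ on $B(x,L)$,
and $\alpha(z)=\sum_u\theta_u(z_x)\theta_u(z_y)\alpha(u)$ elsewhere. Induction
on $\lfloor d(z,x)\rfloor$ gives
$$
\alpha(z)\ge1-O(W^2)\sum_{L\le t\le d(z,x)}t^{-2}\ge1-O(W^2/L).
$$
Thus $\|P_x-P_y\|_1\le2\|\sqrt{P_x}-\sqrt{P_y}\|_2=O(W/\sqrt L)$.

For $d(o,x)\ge3L$ let $\mu'_x$ be the expectation of the uniform measure on the
visited states $z$ with $2L\le d(z,x)\le3L$. There are at least $L/5-1$ of them.
On a path possible for both chains, the sets used for $x$ and for $y$ differ in
$O(W)$ states. So $\|\mu'_x-\mu'_y\|_1=O(W/\sqrt L)$. Finally put
$\mu_x=\chi(x)\delta_o+(1-\chi(x))\mu'_x$, where $\chi:X\to[0,1]$ is
$1/L$-Lipschitz, equals $1$ on $B(o,4L)$ and vanishes outside $B(o,5L)$. Take
$L$ large and $D=5L$.
\end{proof}

We fix a nonprincipal ultrafilter on $\N$. Our index sets are powers of $\N$,
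and ``for almost all $(W,n)$'' means ``for almost all $W$, for almost all $n$''.
So a limit over $(W,n)$ is a limit over $n$ followed by a limit over $W$. For a
sequence $x=(x_n)$ in $X$, let $X_x$ be the ultralimit of $(X,x_n)$, without
rescaling. It is a complete CAT(0) space. We write $x\sim y$ if
$\lim d(x_n,y_n)<\infty$.

We often use the following remark. If a property holds for almost all $n$ along
every sequence of points, then for almost all $n$ it holds at all points.
Otherwise one could choose a sequence of counterexamples.

Let $\mathcal X$ be the class of complete CAT(0) spaces whose finite subsets
embed in $X$ with arbitrarily small additive error. It is closed under
ultralimits and under passing to closed convex subsets. Flats in its members
have dimension $\le r$. For $C\in\mathcal X$ let $\kappa(C)\le r$ be the largest
$k$ such that $C$ embeds isometrically in some $\R^k\times Y\in\mathcal X$. The
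inequality $\kappa\ge k$ passes to ultralimits. It holds for $C$ as soon as all
finite subsets of $C$ embed in such products, as one sees by taking an
ultralimit over the finite subsets.

\begin{lem}\label{bus}
Let $C\in\mathcal X$, and let $\gamma_c$ be rays in $C$ from a point $q$,
indexed by a probability space so that all functions
$c\mapsto d(y,\gamma_c(t))$ are measurable. Let $b_c$ be their Busemann
functions. Suppose that $q$ belongs to the set $Z$ of minimum points of
$b=\int b_c\,dc$. Then one of the following holds.

(1) $\kappa(Z)>\kappa(C)$.

(2) $C=V\times C'$ with $V$ Euclidean, $\gamma_c(t)=(tv_c,q')$ for almost all
$c$, and $\int v_c\,dc=0$. Moreover, $V$ is the closed convex cone generated by
the support of the law of $v_c$.
\end{lem}
\begin{proof}
Embed $C$ in $\R^k\times Y\in\mathcal X$ with $k=\kappa(C)$, so that
$q\in\{0\}\times Y$. Write $\gamma_c(t)=(tv_c,\eta_c(s_ct))$ with
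$|v_c|^2+s_c^2=1$, where $\eta_c$ is a ray if $s_c>0$. Then
$b_c=-\langle v_c,\cdot\rangle+s_cb_{\eta_c}$.

Suppose that the set $\{s_c>0\}$ is not null. Let $Z_1\subset Z$ be finite. On
segments between points of $Z_1$ the function $b$ is constant and every $b_c$ is
convex, so almost every $b_c$ is affine. Take such a $c$ with $s_c>0$. If
$y\ne y'$ are projections to $Y$ of points of $Z_1$, then $b_{\eta_c}$ is affine
on $[y,y']$. By the first variation formula, the rays from $y$ and $y'$
asymptotic to $\eta_c$ make angles with $[y,y']$ whose sum is $\pi$. Hence they
stay at a constant distance~\cite[II.9.3]{BH}.

So sliding $Z_1$ along these rays for a time $t$ is an isometric embedding. In
the ultralimit as $t\to\infty$ the rays become parallel lines. Thus $Z_1$ embeds
in a space $\R^{k+1}\times Y'\in\mathcal X$, and (1) holds.

Now let $s_c=0$ almost everywhere, and let $V\subset\R^k$ be the cone described
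in (2). Being closed and convex, $C$ is taken to itself by translations from
$V$. The vector $\bar v=\int v_c\,dc$ lies in $V$, and
$b=-\langle\bar v,\cdot\rangle$ is bounded below on $C$. So $\bar v=0$. Then
every linear function nonnegative on $V$ vanishes on $V$. Hence $V$ is a linear
subspace, and (2) holds.
\end{proof}

\section{Flattening}

\begin{defin}
A {\em $j$-system} consists of numbers $m_n$ with $\lim m_n=\infty$ and of the
following data for almost all indices $n$:
\begin{itemize}
\item a set $A_n\subset X$;
\item a map $p_n:X\to X$, not necessarily continuous, such that
$\sup_xd(x,p_n(x))<\infty$ and $d(p_n(x),p_n(y))\le d(x,y)+1/m_n$ whenever
$d(x,y)\le m_n$;
\item for each $a\in A_n$, an $m_n$-chart $e_a:\R^j\to X$ with
$d(e_a(0),p_n(a))\le1/m_n$.
\end{itemize}
We usually omit the index. A {\em point of the system} is a sequence $a=(a_n)$
with $a_n\in A_n$ for almost all $n$. Its charts converge to a $j$-flat
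$F_a\subset X_{p(a)}$ through $p(a)$.

A {\em model} at $a$ is a closed convex set $C=\R^j\times Y\subset X_{p(a)}$
such that $p(x)\in C$ for every sequence $x\sim a$ in $X$, and $F_{a'}$ is a
{\em leaf} $\R^j\times\{y\}$ for every point $a'\sim a$ of the system. The
system has {\em type $(j,k)$} if every point has a model with $\kappa(C)\ge k$.
It is {\em flat}, or of type $(j,\infty)$, if $F_a$ itself is a model at every
point $a$.
\end{defin}

\begin{thm}\label{dec}
There is $M$, depending only on $r$, with the following property. Let
$\mathcal P$ be a collection of subsets of $X$ such that for every flat system
almost all $A_n$ belong to $\mathcal P$. Then $X$ is a union of $M$ members of
$\mathcal P$.
\end{thm}
\begin{proof}
We claim that in a system of type $(j,k)$ almost every $A_n$ is a union of
$M(j,k)$ members of $\mathcal P$, where $M(j,k)$ depends only on $j,k,r$. This
suffices, since $A_n=X$ and $p_n=\mathrm{id}$ give a system of type $(0,0)$.

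We order the types lexicographically and use downward induction. For $k=\infty$
the claim is the hypothesis. If $j>r$ or $r<k<\infty$, almost all $A_n$ are
empty. So consider a system of type $(j,k)$ with $j,k\le r$. We shall split
$A_n$ into $r+3$ parts which form systems of larger types.

\smallskip
{\em The map $q$.} Let $W\ge2$ be an integer, $\tau=W^7$ and $\eps=W^{-9}$. Take
$D$ and $\mu_x$ from Proposition~\ref{A}. Move each $u\in\Lambda$ with
$d(u,A_n)\le D$ to a point of $A_n$ within distance $2D$, and discard the other
points of $\Lambda$. This turns $\mu_x$ into a measure on $A_n\cap B(x,3D)$,
denoted by the same letter. Its mass is at most $1$, and equals $1$ for
$x\in A_n$. The estimate of Proposition~\ref{A} persists. For $c\in A_n$ let
$K_c$ be the closure of the image under $e_c$ of the ball of radius
$100(D+\tau)$. Put
$$
h_c=\sqrt{1+d(\cdot,K_c)^2},\qquad f_x=\sum_c\mu_x(c)h_c,
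$$
and let $q(x)$ be a minimum point of $\Phi_x=f_x+d(\cdot,p(x))^2/(2\tau)$. Since
$f_x$ is $1$-Lipschitz, $d(p(x),q(x))\le2\tau$.

Keep $W$ fixed and pass to the limit over $n$. Let $C=\R^j\times Y$ be a model
at $a$, and let $x\sim a$. The measure $\mu_x$ has boundedly many atoms $c$, and
each $F_c$ is a leaf of $C$. On $B(p(x),10\tau)$ we have
$d(\cdot,K_c)=d(\cdot,F_c)$, so in the limit we may replace $K_c$ by $F_c$. Then
$f_x$ is convex and constant on leaves, and
$$
\Phi_x(y)\ge\Phi_x(q(x))+d(y,q(x))^2/(2\tau).
$$
The projection to $C$ does not increase $\Phi_x$. Hence $q(x)\in C$, and $q(x)$
has the same $\R^j$-coordinate as $p(x)$.

Let $d(x_n,x'_n)\le W$. Then $f_x-f_{x'}$ is $\eps$-Lipschitz. Adding the last
inequality for $(x,y=q(x'))$ and for $(x',y=q(x))$, and using~\eqref{quad}, we
get
\begin{equation}\label{lip}
d(q(x),q(x'))\le d(p(x),p(x'))+\tau\eps\le d(x,x')+W^{-2}.
\end{equation}
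This also holds when $x$ is not equivalent to any point of the system, since
then $q=p$ at $x$ and $x'$. So $q$ can serve as the map of a system indexed by
$(W,n)$. Differentiating $\Phi_x$ along $[q(x),y]$ gives
\begin{equation}\label{slope}
f_x(y)\ge f_x(q(x))-\tau^{-1}d(p(x),q(x))\,d(y,q(x)).
\end{equation}

For $a\in A_n$ and $0<s\le1$ let $e^s_a(v)$ be the point at the fraction $s$ of
the way from $q(a)$ to $e_a(v/s)$. In the limit over $n$, the map $e_a^s$ is the
parallel translate of $e_a$ to the leaf at the fraction $s$ of the way from
$q(a)$ to $p(a)$.

\smallskip
{\em Part I} consists of the points $a\in A_n$ with $d(p(a),q(a))\ge W$. The new
map takes $x$ to the midpoint of $[p(x),q(x)]$. It satisfies the required
estimate by convexity of the metric. The new charts are
$$
(v,t)\mapsto e_a^{s}(v),\qquad s=\tfrac12+t/d(p(a),q(a)),\quad|t|\le W/4,
$$
extended arbitrarily to $\R^{j+1}$. Let $W\to\infty$ with $d(a,x)$ bounded.
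By~\eqref{lip}, the strip formed by the leaves through $[p(x),q(x)]$ has width
at least $W-2d(a,x)-1$, and is within Hausdorff distance $d(a,x)+1$ of the strip
of $a$. Seen from the midpoints, these strips converge to parallel
$(j+1)$-flats. Their parallel set is a model. So we have a system of type
$(j+1,0)$ indexed by $(W,n)$.

In all the other parts the new map is $q$. We put $e'_a=e_a^s$ with $s=W^{-2}$.
In the limit over $(W,n)$ this chart parametrizes the leaf through $q(a)$. For
$a$ outside Part~I and $d(a,x)<W$, the limit over $n$ satisfies
$d(p(x),q(x))\le4W$. So the coefficient in~\eqref{slope} is at most $4W^{-6}$.

\smallskip
{\em Part II} consists of the remaining points with
$\mu_a\{c:h_c(q(a))\le W\}\ge1/W$. We use the charts $e'_a$. Pass to the limit
over $n$, let $d(a,x)<W$, and join the projections of $q(a)$ and $q(x)$ to $Y$
by a unit speed segment. Its length is $\ell\le W+1$. Along it $(h_c^2)''\ge2$
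as a distribution, and $(h_c')^2\le1-h_c^{-2}$. So $h_c''\ge h_c^{-3}$, and
therefore $f_a''\ge W^{-1}(3W)^{-3}$.

By~\eqref{slope} for $a$ and for $x$, the derivative of $f_a$ is at least
$-4W^{-6}$ at the beginning of the segment and at most $4W^{-6}+\eps$ at its
end. Hence $\ell\le243W^{-2}$. Letting $W\to\infty$ we see that this system is
flat.

\smallskip
{\em The remaining points.} For such a point $a$ and an atom $c$ of $\mu_a$, let
$\gamma_{a,c}$ be the unit speed geodesic from $q(a)$ to a nearest point of
$K_c$, constant after its arrival. Take a sequence of these points $a$ and pass
to the limit over $(W,n)$. The models converge to a set
$C=\R^j\times Y\subset X_{q(a)}$ with $\kappa(C)\ge k$. We identify $Y$ with the
slice through $q(a)$.

The measures $\mu_a$ define the Loeb probability measure on the sequences of
atoms~\cite{Lo}. For this measure, integration of uniformly bounded functions
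commutes with the limit. Since $\eps\to0$, the measures $\mu_x$ with $x\sim a$
give the same integrals.

For almost all $c$ we have $h_c(q(a))\to\infty$, so $\gamma_{a,c}$ converges to
a ray $\gamma_c$ in $Y$. The limit of $h_c-h_c(q(a))$ is $1$-Lipschitz and
decreases with unit speed along the rays of $C$ asymptotic to $\gamma_c$. So it
is the Busemann function $b_c$. By~\eqref{slope}, all points $q(x)$ with
$x\sim a$ belong to the set $Z=\R^j\times Z_0$ of minimum points of
$b=\int b_c\,dc$ on $C$.

Let $N$ be a positive integer. Call a remaining point $a\in A_n$ {\em
$N$-balanced} if there are an $N$-chart $E:\R^j\times\R^l\to X$ with
$1\le l\le r$ and unit vectors $v_c\in\R^l$ such that each of the numbers
$$
\sup_{|v|\le N}d(E(v,0),e'_a(v)),\qquad\Bigl|\int v_c\,d\mu_a\Bigr|,\qquad
\int\sup_{0\le t\le N}d(E(0,tv_c),\gamma_{a,c}(t))\,d\mu_a
$$
is at most $1/N$.

\smallskip
{\em Part III} consists of the remaining points that are not $N$-balanced, with
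the charts $e'_a$. Here $N$ is fixed. Suppose that alternative (2) of
Lemma~\ref{bus} holds for $C$ in the limit over $(W,n)$. Then the flat $V$
through $q(a)$ lies in $Y$, so $\R^j\times V$ is a flat in $X_{q(a)}$. Represent
a sufficiently fine finite net of its $N$-ball by sequences in $X$. This gives
$N$-charts $E$. Choose each $v_c$ so that $t\mapsto E(0,tv_c)$ is nearly as
close as possible to $\gamma_{a,c}$ on $[0,N]$. The limits of the three numbers
are then as small as we wish. So $a$ is $N$-balanced for almost all indices, a
contradiction.

Thus $\kappa(Z)>k$. Since $Z$ is a model, this system has type $(j,k+1)$.

\smallskip
{\em Parts} IV$_1,\dots,$ IV$_r$. For each $N$-balanced point fix $E$ and $v_c$.
Let $\lambda_1\ge\dots\ge\lambda_l$ be the eigenvalues of
$\int v_c\otimes v_c\,d\mu_a$, and put $\lambda_{l+1}=0$. Their sum is $1$, so
$\lambda_i-\lambda_{i+1}\ge r^{-2}$ for some $i$. Put $a$ in Part IV$_i$. Its
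new chart is the restriction of $E$ to $\R^j\times V_i$, where $V_i$ is spanned
by the first $i$ eigenvectors. We index this system by $(N,W,n)$.

The above description of $C$, $\gamma_c$ and $Z$ is valid in the limit over
$(N,W,n)$ as well. Now $E$ converges to a flat, $\gamma_c(t)=E(0,tv_c)$ for
almost all $c$, and $\int v_c\,dc=0$. As in Lemma~\ref{bus}, the closed convex
cone $V$ generated by the support of the law of $v_c$ is a linear subspace. The
flat $E(0\times V)$ lies in $Y$ by convexity, and $b$ is constant on it. So it
lies in $Z_0$.

Apply Lemma~\ref{bus} to the space $Z_0$. Since $b$ is constant there,
alternative (1) is impossible. Therefore $Z=\R^j\times V\times Z'$. By the gap
between the eigenvalues, the limit $V_i$ is the subspace of $V$ spanned by the
first $i$ eigenvectors of $\int v_c\otimes v_c\,dc$.

Let $a'\sim a$ be another point of this system. Almost all its rays start at
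$q(a')\in Z$ and are asymptotic to the corresponding rays $\gamma_c$. So they
have the same directions $v_c\in V$, and define the same subspace $V_i$. Hence
all the new flats are leaves of the splitting of $Z$ with the factor
$\R^j\times V_i$. So $Z$ is a model, and the system has type $(j+i,0)$.

\smallskip
By induction we can fix $N$ such that the claim holds for all Parts IV$_i$ for
almost all $(W,n)$. Then we can fix $W$ such that it holds for all $r+3$ parts
for almost all $n$. This completes the induction.
\end{proof}

\section{Asymptotic dimension}

We recall that $X$ has finite asymptotic dimension if there is $N$ such that for
every $R$ there is a uniformly bounded cover of $X$ with at most $N$ members
meeting any $R$-ball. Equivalently, for every $\eps>0$ there is a partition of
unity with uniformly bounded supports which is $\eps$-Lipschitz as a map to
$\ell_1$, and whose multiplicity is bounded independently of $\eps$.

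Let $u$ be a point of a complete CAT(0) space. For $x$ in the space or in its
boundary, let $x^t$ be the point at distance $\min\{t,d(u,x)\}$ from $u$ on the
geodesic to $x$. Put $d_u(x,y)=\sup_{t\ge0}2^{-t}d(x^t,y^t)$.

Consider a flat $j$-system with $j\ge1$. For $a\in A_n$ let $\Sigma_a$ be the
image under $e_a$ of the sphere of radius $m_n$. For $u\in\Lambda$ put
$$
A_u=\{a\in A_n:d(p(a),u)\le1\},
$$
and for $a,a'\in A_n$ let $\varrho_u(a,a')$ be the Hausdorff distance between
$\Sigma_a$ and $\Sigma_{a'}$ with respect to $d_u$. If $u\sim p(a)$, then by
comparison the limits of geodesics from $u$ to $\Sigma_a$ are exactly the rays
from $u$ to $\partial F_a$. So if also $u\sim p(a')$, the limit of
$\varrho_u(a,a')$ is the Hausdorff distance between $\partial F_a$ and
$\partial F_{a'}$.

\begin{lem}\label{Q}
There is $d_0=d_0(X)$ such that for every sequence $u$ in $\Lambda$ the
ultralimit $Q$ of the pseudometric spaces $(A_u,\varrho_u)$ is compact and has
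dimension at most $d_0$.
\end{lem}
\begin{proof}
The space $(\partial X_u,d_u)$ is complete. Cover $X_u$ by the open $2$-balls
centered at the limit points of $\Lambda$, and pull this cover back by
$\xi\mapsto\xi^T$. We get a finite open cover of $\partial X_u$ of multiplicity
at most some $N_0=N_0(X)$. Its mesh is $O(1/T)$ by convexity. So $\partial X_u$
is compact and has dimension less than $N_0$. The complete space $Q$ embeds
isometrically in the space of closed subsets of $\partial X_u$. Hence it is
compact.

Let $\tilde Q$ be the set of boundary maps $\phi:S^{j-1}\to\partial X_u$ of the
isometries $(\R^j,0)\to(F_a,p(a))$, $a\in A_u$, with the uniform metric. They
satisfy
$$
t|v-w|-2\le d(\phi(v)^t,\phi(w)^t)\le t|v-w|.
$$
A uniform limit of such maps has its image in $Q$ and satisfies the same
inequalities. So it is an isometry onto a round sphere $\partial F_a$, and
belongs to $\tilde Q$. By the Ascoli theorem $\tilde Q$ is compact.

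Evaluation at the $2j$ signed basis vectors embeds $\tilde Q$ in
$(\partial X_u)^{2j}$. Indeed, the distance between two isometric embeddings of
$\R^j$ is a convex function, so it is bounded if it is bounded on the axes. Thus
$\dim\tilde Q\le2rN_0$. The orthogonal group acts freely on $\tilde Q$ with
orbit space $Q$. The orbit map of a free action of a compact Lie group on a
metric space has local sections~\cite{Gl}. Hence $\dim Q\le2rN_0$.
\end{proof}

By Ostrand's theorem~\cite{O}, for all $N$ and $\eta>0$ there are $N$ finite
families of pairwise disjoint closed subsets of $Q$ of diameter $<\eta$, such
that each point is covered by all but at most $d_0$ of the families. Since $Q$
is compact, for almost all $n$ there is a map $A_u\to Q$ with any prescribed
positive additive error. Pulling the families back, for every sequence $u$, we
obtain the following.

\smallskip\noindent
$(*)$ {\em For all $N$ and $\eta>0$ there is $\lambda>0$ such that, for almost
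all $n$, every $(A_u,\varrho_u)$ has $N$ families of $\lambda$-separated sets of
diameter $<\eta$, with each point covered by all but at most $d_0$ of the
families.}

\begin{thm}\label{asdim}
The space $X$ has finite asymptotic dimension.
\end{thm}
\begin{proof}
Fix $R\ge1$ and a flat $j$-system. We show that almost every $A_n$ has a
uniformly bounded partition with at most $M_1$ parts meeting each ball $B(a,R)$,
$a\in A_n$, where $M_1$ depends only on $X$. Theorem~\ref{dec} then gives a
uniformly bounded cover of $X$ with at most $MM_1$ members meeting any
$R/2$-ball. For $j=0$ it suffices to sort the points $a$ by a point of $\Lambda$
nearest to $p(a)$. Let $j\ge1$.

Call $S\subset\Lambda$ a {\em tile} if it has diameter at most $5R$ and at least
$(R/3)^j$ points. For almost all $n$ and all $a\in A_n$, the set $S_a$ of points
of $\Lambda$ within distance $1$ of $e_a(B(0,R))$ is a tile. Indeed, $B(0,R)$ is
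covered by $|S_a|$ sets of diameter $\le3$.

Color the tiles with finitely many colors, say $N_1$, so that distinct
intersecting tiles have different colors. For a collection $\mathcal S$ of
tiles, go through the colors in order and select every tile of $\mathcal S$
which misses those already selected. This gives a maximal disjoint subcollection
$I(\mathcal S)$. Whether $S\in I(\mathcal S)$ depends only on the members of
$\mathcal S$ in the $5RN_1$-neighborhood of $S$. Put $\rho=5RN_1+12R$, and let
$\mathcal W_u$ be the set of tiles contained in $B(u,\rho)$. The cardinalities
of the sets $\mathcal W_u$ are bounded by some $N$.

Let $A_S$ be the union of the sets $A_u$ with $S\in\mathcal W_u$. We construct
subsets $A_S^+,A_S^-\subset A_S$, for all tiles and indices, which are {\em
separated}: for all sequences $S$, $a\in A^+_S$ and $a'\in A^-_S$ we have
$\partial F_a\ne\partial F_{a'}$. Equivalently, there is $\eta>0$ such that for
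almost all $n$
\begin{equation}\label{sep}
\varrho_u(a,a')\ge\eta\qquad\text{whenever }S\in\mathcal W_u,\ a\in A_S^+,\
a'\in A_S^-.
\end{equation}

Let $\Cone(u,\Sigma_a)$ be the union of the geodesics from $u$ to $\Sigma_a$,
and put
$$
\theta_S(a)=\max_{u,v\in S}d(v,\Cone(u,\Sigma_a)).
$$
We start with $A^+_S=\{\theta_S\le3\}$ and $A^-_S=\{\theta_S\ge4\}$. These sets
are separated, since the limit of $\theta_S(a)$ depends only on $S$ and
$\partial F_a$. The limit of $\Cone(u,\Sigma_a)$ is within Hausdorff distance
$d(u,F_a)$ of $F_a$. This has two consequences. First, $a\in A^+_{S_a}$ for
almost all $n$. Second, a tile $S$ that meets $S_a$ and satisfies
$a\notin A_S^-$ lies, in the limit, within distance $5$ of $F_a$.

Now color $\Lambda$ with finitely many colors so that distinct points of the
same color are more than $2\rho$ apart. We enlarge the sets $A^\pm_S$ once for
each color. Take $\eta$ from~\eqref{sep}, and apply $(*)$ with $N$ and $\eta/3$.
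For each $u$ of the current color, assign different families in $A_u$ to
different tiles $S\in\mathcal W_u$. Add to $A_S^+$ the members of the family of
$S$ whose $\varrho_u$-distance to $A_S^+$ is at most $\eta/3$, and add the other
members to $A^-_S$. Each tile is treated for at most one $u$. The new sets are
$\min\{\lambda,\eta/3\}$ apart for $\varrho_u$, so they are again separated.

After the last color, each $a\in A_u$ lies in $A^+_S\cup A^-_S$ for all but at
most $d_0$ tiles $S\in\mathcal W_u$. Take $\eta$ from~\eqref{sep} for the final
sets, choose $u_S\in S$, and for $a\in A_n$ put
$$
\mathcal S(a)=\{S:\varrho_{u_S}(a,A^+_S)\le\eta/2\}.
$$
Since $S_a\in\mathcal S(a)$, we can choose a tile $z(a)\in I(\mathcal S(a))$
meeting $S_a$. The map $p_n$ has bounded displacement, so the fibers of $z$ are
uniformly bounded.

Let $a\in A_u$ and let $a'$ range over $A_n\cap B(a,R)$. The system is flat, so
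for almost all $n$ we have $\varrho_{u_S}(a,a')<\eta/2$ for all such $u,a,a'$
and all $S\in\mathcal W_u$. Thus $S\in\mathcal S(a')$ if $a\in A^+_S$, and
$S\notin\mathcal S(a')$ if $a\in A_S^-$. Hence $\mathcal S(a')\cap\mathcal W_u$
takes at most $2^{d_0}$ values.

The tiles $z(a')$ lie in $B(u,11R)$. By the choice of $\rho$, those which
correspond to one of these values are equal or disjoint. In the limit they all
lie within distance $5$ of $F_{a'}=F_a$. This part of $B(u,11R)$ contains
$O(R^j)$ points of $\Lambda$, while each tile has at least $(R/3)^j$ points. So
the number of tiles $z(a')$ is bounded in terms of $X$ alone.
\end{proof}

\section{$\ell_\infty$-cohomology}

A $k$-cochain on $X$ is a function on $X^{k+1}$, with the usual coboundary
$\delta$. With any coefficients, the complex of all cochains is acyclic in
positive dimensions. For a real cochain $z$ let $\|z\|_R$ be the supremum of
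$|z|$ over the tuples of diameter $\le R$. Let $C^*_{(\infty)}$ be the complex
of cochains with $\|z\|_R<\infty$ for all $R$. Let $C^*_{(0)}$ be its subcomplex
of cochains that, for every $R$, tend to zero at infinity on the tuples of
diameter $\le R$.

We need two elementary facts.

(a) If $|g(x)-g(y)|\le Ld(x,y)+\eta$ for a function $g$ on a subset of a
pseudometric space, then $\sup_y(g(y)-Ld(\cdot,y))$ is an $L$-Lipschitz function
on the whole space which is $\eta$-close to $g$.

(b) For functions on $\Delta^k$ with bounded values and Lipschitz constants, the
integral $\int g_0\,dg_1\wedge\dots\wedge dg_k$ changes by $O(\eta)$ when they
are replaced by $\eta$-close functions of the same kind. This follows from
Stokes' formula, replacing one function at a time. By smoothing, the integral
vanishes if $g_i=\alpha_i\circ\beta$ with $\alpha_i$ and
$\beta:\Delta^k\to\R^r$ Lipschitz and $r<k$.

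\begin{thm}\label{linf}
For $k>r$ we have $H^k(C^*_{(\infty)})=H^k(C^*_{(0)})=0$.
\end{thm}
\begin{proof}
Let $M$ be as in Theorem~\ref{dec}. We shall choose a large integer $n$, and
then a small $\eta<1/200$. By that theorem $X=A_1\cup\dots\cup A_M$, and there
are maps $p_i:X\to X$ of bounded displacement such that:
\begin{itemize}
\item $d(p_i(x),p_i(y))\le d(x,y)+\eta/n$ whenever $d(x,y)\le1/\eta$;
\item for $a\in A_i$, the set $p_i(B(a,10))$ admits a map to $\R^r$ changing
distances by at most $\eta$.
\end{itemize}
Indeed, in a flat system $p(B(a,10))$ lies, in the limit, in $F_a$.

Let $w=p_{i_n}\circ\dots\circ p_{i_1}$. This map, like every shorter
composition, increases distances not exceeding $100$ by at most $\eta$. So
$d(w(x),w(y))\le2d(x,y)+\eta$ for all $x,y$. Apply (a) with $L=2$ to the
functions $\psi_u\circ w$, and normalize. We get a partition of unity $\pi^w_u$,
$u\in\Lambda$, by $O(1)$-Lipschitz functions. It satisfies
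$|\pi^w_u-\pi_u\circ w|=O(\eta)$, and $\pi^w_u(x)=0$ unless $d(w(x),u)\le3$.
Define, in all dimensions,
$$
(T_wz)(\sigma)=\sum_{u_0,\dots,u_k\in\Lambda}z(u_0,\dots,u_k)
\int_{[\sigma]}\pi^w_{u_0}\,d\pi^w_{u_1}\wedge\dots\wedge d\pi^w_{u_k}.
$$
By Stokes' formula and the identity $\sum_u\pi_u^w=1$, this is a cochain map.
Only tuples $(u_i)$ of diameter $\le6$ contribute. Hence
$\|T_wz\|_R\le L_R\|z\|_6$, with $L_R$ independent of $w,n,\eta$.

Let $\sigma=(x_0,\dots,x_k)$ have diameter $\le6$. Call the word $w$ {\em good}
for $\sigma$ if $p_{i_{l-1}}\cdots p_{i_1}(x_0)\in A_{i_l}$ for some $l$. The
proportion of words that are not good is at most $(1-1/M)^n$. For a good word,
compose $p_{i_l}\cdots p_{i_1}[\sigma]$ with the above map to $\R^r$. We obtain
$\beta_0:\Delta^k\to\R^r$, which is $O(1)$-Lipschitz up to an error $O(\eta)$.
The functions $g_u=\pi^w_u\circ[\sigma]$ satisfy
$$
|g_u(t)-g_u(t')|=O\bigl(|\beta_0(t)-\beta_0(t')|+\eta\bigr).
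$$
By (a), $g_u$ is $O(\eta)$-close to $\alpha_u\circ\beta$, where
$\alpha_u:\R^r\to\R$ and $\beta:\Delta^k\to\R^r$ are $O(1)$-Lipschitz. By (b),
$|(T_wz)(\sigma)|=O(\eta)\|z\|_6$.

Let $T$ be the average of $T_w$ over all $M^n$ words. For suitable $n$ and
$\eta$ we have $\|Tz\|_6\le\frac12\|z\|_6$ in dimension $k$. So
$\|T^iz\|_R\le2^{1-i}L_R\|z\|_6$ for $i\ge1$.

The operator $T$ is dual to a chain map $T_*$ that preserves augmentation. On
tuples of any bounded diameter, $T_*$ has bounded $\ell_1$-norm and bounded
displacement. The same is true of the chain homotopy defined inductively by the
cone formula $H_*\sigma=x_0*(\sigma-T_*\sigma-H_*\partial\sigma)$. So $T$ and
the dual homotopy $H$ preserve both complexes and are continuous for the
seminorms $\|\cdot\|_R$. For a $k$-cocycle $z$ we have $z-Tz=\delta Hz$. The
series $\sum_{i\ge0}HT^iz$ converges in every seminorm, and its coboundary is
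$z$. If $z\in C^k_{(0)}$, then the sum lies in $C^{k-1}_{(0)}$.
\end{proof}

\section{Cohomology of the Higson compactification for the $C_0$ coarse
structure}

We begin with a construction that serves both compactifications. Let $bX$ be
$h_0X$ or $\overline X$. Call a map from $X$ to a metric space {\em admissible}
if it is uniformly continuous in the first case, and continuous and slowly
oscillating in the second. Admissible maps are uniformly continuous in both
cases. A map to a compact metric space extends over $bX$ if and only if it is
admissible~\cite[\S3]{DG},~\cite[\S3]{DFW}.

Let $k\ge1$, let $G$ be $\Z$ or $\Z_p$, and let $\alpha\in\check H^k(bX;G)$.
Then $\alpha=f^*[c]$, where $f:bX\to K$ is a map to a finite simplicial complex
and $c$ is an alternating simplicial cocycle. All complexes carry the
$\ell_1$-metric.

Put $\phi=f\circ\bary\circ\,\pi$. Assign to $x$ the image under $f$ of the
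geodesic from $x$ to $\bary\pi(x)$. By the Ascoli theorem this is an admissible
map to a compact set of paths. So $\phi$ extends over $bX$, and the extension is
homotopic to $f$.

Let $\eps_0=1/(2\dim K+2)$. Call a subset of $K$ {\em small} if its diameter is
less than $\eps_0$. Call a tuple $\sigma$ in $X$ small if $f\circ[\sigma]$ has
small image. For $y\in K$ choose a vertex $v(y)$ with the largest coordinate. If
$\{y,y'\}$ is small, then every vertex whose coordinate at $y'$ exceeds $\eps_0$
belongs to the carrier of $y$. So
$$
\hat c(y_0,\dots,y_k)=c(v(y_0),\dots,v(y_k))
$$
is a cocycle on the small tuples in $K$. Evaluating it on the vertices, we
regard it also as a cocycle on the small singular simplices.

Let $\rho$ be the standard chain retraction onto the small singular
chains~\cite[proof of Proposition~2.21]{H}. The $\ell_1$-norm of its value on a
simplex is bounded in terms of the number of barycentric subdivisions needed to
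make that simplex small. Put
$$
z(\sigma)=\hat c\bigl(\rho(f\circ[\sigma])\bigr).
$$
This is a $G$-valued cocycle on $X$, and
$z(\sigma)=\hat c(\phi(x_0),\dots,\phi(x_k))$ for small $\sigma$. If $G=\Z$,
then $z\in C^k_{(\infty)}$, since the maps $f\circ[\sigma]$ with $\sigma$ of
bounded diameter are equicontinuous.

\begin{prop}\label{crit}
Let $z=\delta w$ for a $G$-valued cochain $w$. Let $\Pi$ be a partition of unity
on $X$ of bounded multiplicity which is admissible as a map to $\ell_1$. Choose
a point $x_U$ in each of its nonempty cozero sets $U$. Suppose that

(1) the tuple $(x,x_{U_0},\dots,x_{U_n})$ is small whenever
$x\in U_0\cap\dots\cap U_n$;

(2) $w$ takes finitely many values on the tuples $(x_{U_1},\dots,x_{U_k})$ with
$U_1\cap\dots\cap U_k\ne\emptyset$.

\noindent Then $\alpha=0$.
\end{prop}
\begin{proof}
Regard $\Pi$ as a map to the nerve $P$, and order the vertices of $P$. By (1),
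the formula $g(U)=v(\phi(x_U))$ defines a simplicial map $g:P\to K$, and
$g\Pi(x)$ lies in the carrier of $\phi(x)$. So the extensions of $g\Pi$ and
$\phi$ take each point of $bX$ to a common simplex, and hence are homotopic. On
$P$ we have $g^*c=\delta w$, where $w$ takes values in a finite set $G_0$.

Let $E$ be the finite $\Delta$-complex whose $n$-simplices, $n\le\dim P$, are
the pairs $(t,s)$ of a simplicial map $t:\Delta^n\to K$ and a $G_0$-valued
simplicial $(k-1)$-cochain $s$ on $\Delta^n$ with $\delta s=t^*c$. Faces are
given by restriction. The maps $t$ define a map $e:E\to K$, and the cochains $s$
define a cochain on $E$ with coboundary $e^*c$. The pair $(g,w)$ defines a map
$\tilde g:P\to E$ with $e\tilde g=g$.

On each simplex, $\tilde g$ is one of finitely many characteristic maps. Two
close points of $P$ are both close to a point of a common face of their
carriers, namely to their normalized minimum. Hence $\tilde g$ is uniformly
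continuous, and $\tilde g\Pi$ extends over $bX$. So $\alpha$ is a pull-back of
$e^*[c]=0$.
\end{proof}

Compose $\pi$ with the barycentric coordinates of an iterated barycentric
subdivision of its target complex. We get a uniformly continuous partition of
unity $\Pi^0$ of bounded multiplicity, whose cozero sets have diameter $\le4$.
It satisfies (1) if the subdivision is fine enough. We fix such a subdivision.

\begin{thm}\label{main1}
Let $X$ be a proper CAT(0) space of bounded geometry and rank $r$. Then
$\check H^k(h_0X)=0$ for $k>r$, and $\check H^k(h_0X)\cong\R$ for
$1\le k\le r$.
\end{thm}
\begin{proof}
Let $k>r$ and $G=\Z$. By Theorem~\ref{linf}, $z=\delta w_0$ with
$w_0\in C^{k-1}_{(\infty)}$. Modulo $\Z$ the cochain $w_0$ is a cocycle of
dimension $k-1\ge1$. So there is a cochain $t$ with values in $[0,1)$ such that
$w=w_0-\delta t$ is integral. We have
\begin{equation}\label{round}
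\delta w=z,\qquad|w-w_0|\le k.
\end{equation}
Proposition~\ref{crit} with $\Pi^0$ gives $\alpha=0$.

For $G=\Z_p$ and any $k\ge1$ the cocycle $z$ is a coboundary, and (2) is
automatic. So $h_0X$ is $\Z_p$-acyclic for all $p$. By the Bockstein sequence,
$\check H^k(h_0X)$ is a rational vector space for $k\ge1$. Since $X$ is
separable, there are at most continuum many maps of $h_0X$ to finite complexes.
It remains to find continuum many classes when $1\le k\le r$.

Put $\ell_i=i^{k+1}$ and $Q_i=[0,\ell_i]^k$. Take a standard triangulation of
$Q_i$ with integer vertices, map the vertices by a sufficiently good chart, and
extend by the simplices $[\sigma]$. We get an $O(1)$-Lipschitz map
$\iota_i:Q_i\to X$ which changes distances by $O(1)$. Define $F_i:X\to\R^k$ by
$$
F_i^l(x)=\max\Bigl\{0,\ \sup_{y\in Q_i}\bigl(y_l-d(x,\iota_i(y))\bigr)\Bigr\},
\qquad l=1,\dots,k.
$$
These functions are $1$-Lipschitz and vanish outside the $\ell_i$-neighborhood
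of $\iota_i(Q_i)$. Choosing the cubes inside much larger charts, we can make
these neighborhoods disjoint and tending to infinity. The map $F_i\iota_i$ is
$O(1)$-close to the inclusion. By Stokes' formula, the integral of its Jacobian
is $\ell_i^k+O(\ell_i^{k-1})$.

For $J\subset\N$ the map $f_J=\sum_{i\in J}F_i/i$ to the torus $T^k=\R^k/\Z^k$
is Lipschitz and slowly oscillating. Let $\alpha_J\in\check H^k(h_0X)$ be the
pull-back of the fundamental class. If $i\in J\setminus J'$, then the volume
form $\omega$ satisfies
\begin{equation}\label{big}
\int_{Q_i}\iota_i^*(f_J^*\omega-f_{J'}^*\omega)=(i+O(1))\,\ell_i^{k-1}.
\end{equation}

Suppose that $\alpha_J=\alpha_{J'}$. By continuity of \v Cech cohomology, there
is a map
$$
h=(f_J,f_{J'},h'):h_0X\to T^k\times T^k\times\R^N
$$
such that the difference of the two volume forms is exact on an open
neighborhood of its image. The restriction $h'|_X$ is a uniform limit of
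Lipschitz maps. So we may assume that $h|_X$ is Lipschitz, with values in a
compact part of this neighborhood. By Stokes' formula, the left side
of~\eqref{big} is at most a constant times $\ell_i^{k-1}$. Hence
$J\setminus J'$ is finite, and similarly so is $J'\setminus J$. Thus there are
continuum many different classes $\alpha_J$.
\end{proof}

\section{Cohomology of the Higson compactification for the bounded coarse
structure}

We keep the notation of Section~6, now with $bX=\overline X$.

\begin{prop}\label{prim}
Let $G=\Z$ and $k>r$. There are an integral cochain $w\in C^{k-1}_{(\infty)}$
with $\delta w=z$ and a number $B$ such that, for every $R$, we have $|w|\le B$
on all tuples of diameter $\le R$ sufficiently far from $o$.
\end{prop}
\begin{proof}
For $y\in K$ let $\lambda(y)$ be the probability vector proportional to
$(\max\{0,y_v-\eps_0\})_v$. Extend $c$ multilinearly. Then
$c'(y_0,\dots,y_k)=c(\lambda(y_0),\dots,\lambda(y_k))$ is a cocycle on the small
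tuples in $K$. Since $c$ is alternating, $c'$ tends to zero with the diameter of
the tuple. The prism formula gives $\hat c-c'=\delta h$ for the bounded cochain
$$
h(y_0,\dots,y_{k-1})=\sum_i(-1)^i
c\bigl(\lambda(y_0),\dots,\lambda(y_i),v(y_i),\dots,v(y_{k-1})\bigr).
$$

Let $h_X$ equal $\phi^*h$ on the small tuples in $X$, and zero on the others.
Since $f$ is slowly oscillating, $z-\delta h_X\in C^k_{(0)}$. By
Theorem~\ref{linf}, this cocycle equals $\delta u$ with $u\in C^{k-1}_{(0)}$.
Round $w_0=h_X+u$ as in~\eqref{round}, and take $B=\sup|h|+k+1$.
\end{proof}

\begin{thm}\label{main2}
Let $X$ be a proper CAT(0) space of bounded geometry and rank $r$. Then
$\check H^k(\overline X)=0$ for $k>r$, and $\check H^k(\overline X)\cong\R$ for
$1\le k\le r$.
\end{thm}
\begin{proof}
Let $k>r$ and $G=\Z$, and take $w$ and $B$ from Proposition~\ref{prim}. By
Theorem~\ref{asdim} there are $1/i$-Lipschitz partitions of unity $\Pi^i$,
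$i\ge1$, with a common bound on the multiplicity. Let their supports have
diameter at most $D_i$, where $4\le D_1\le D_2\le\dots$.

Choose $t_i>0$ with $t_{i+1}\ge t_i+i$ such that, whenever $d(o,x)\ge t_i$, all
tuples in $B(x,D_i)$ are small and $|w|\le B$ on this ball. Let $\chi_i$,
$i\ge0$, be the piecewise linear functions of $d(o,\cdot)$ with sum $1$ such
that $\chi_0=1$ on $[0,t_1]$ and $\chi_i$ is supported in $[t_i,t_{i+2}]$, with
$\chi_i(t_{i+1})=1$, for $i\ge1$. The function $\chi_0$ is supported in
$[0,t_2]$.

The products $\chi_i\Pi^i$, $i\ge0$, form a continuous slowly oscillating
partition of unity $\Pi$ of bounded multiplicity. Given $x$, let $i$ be the
largest index with $\chi_i(x)>0$. If $i\ge1$, then $d(o,x)\ge t_i$ and all
cozero sets containing $x$ lie in $B(x,D_i)$. If $i=0$, they all come from
$\Pi^0$. So both conditions of Proposition~\ref{crit} hold, and $\alpha=0$.

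The same construction, without the requirement on $w$, works for $G=\Z_p$ and
all $k\ge1$. As before, it follows that $\check H^k(\overline X)$ is a rational
vector space of cardinality at most continuum. The maps $f_J$ are slowly
oscillating, so the classes $\alpha_J$ come from $\overline X$ under the natural
map $h_0X\to\overline X$. Hence $\check H^k(\overline X)$ has cardinality
continuum for $1\le k\le r$.
\end{proof}

\begin{question}
Do Theorems~\ref{main1} and~\ref{main2} extend to proper spaces of bounded
geometry with a convex geodesic bicombing, if the rank is defined by means of
normed spaces?
\end{question}

\end{document}
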